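# Black-Box Reductions and ε-BIC to BIC Transformations for Dynamic Mechanism Design

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether Bayesian mechanism design reduces to algorithm design when private information evolves over time. There are $n$ agents and $T$ periods, and each agent privately observes a Markov process with $k$ states. The answer is governed by the *lifetime* $L\le T$ of private information.

- Every online algorithm, under any feasibility constraint, can be turned into an **exactly** Bayesian incentive compatible (BIC) dynamic mechanism that loses at most $\varepsilon$ per agent and period. The running time is $\mathrm{poly}(n,T)\cdot(2kL/\varepsilon)^{O(L^2)}$. It is fully polynomial for every fixed horizon, and for every horizon when types are independent over time. In downward-closed settings, the same construction gives a dynamic $\varepsilon$-BIC to BIC transformation that preserves both revenue and welfare.
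- Exponential dependence on $L$ is necessary. There are single-agent instances with $\mathrm{poly}(T)$ states on which a trivial algorithm is almost optimal, while every approximately BIC mechanism making $2^{o(T)}$ queries obtains almost no welfare. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, the same holds for polynomial-time mechanisms that see the code of the algorithm.

## 1 Introduction

How much harder does an optimization problem become when its input is held by strategic agents? For static Bayesian problems with explicit type spaces, incentives cost only polynomial time. Any algorithm can be made exactly BIC with almost the same welfare [HL10, BH11, HKM15, DHKN17]. Cai, Oikonomou, Velegkas and Zhao [COVZ19] completed the picture for revenue by giving an efficient transformation from $\varepsilon$-BIC to exactly BIC mechanisms.

In these results each agent learns her type once and reports it once. In repeated advertising auctions, cloud scheduling or subscription pricing, agents keep learning, and today's allocation changes tomorrow's values. The general truthful mechanisms for such problems are the dynamic versions of VCG [CPS06, BV10, AS13]. They need an exactly optimal policy for a Markov decision process with $k^n$ states, and finding one is PSPACE-hard already for restless bandits [PT99]. An approximate policy does not preserve their incentives. This is the difficulty that black-box reductions removed in the static case. We determine when they can remove it in the dynamic case.

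> **Result I.** Dynamic mechanism design for welfare reduces to online algorithm design, with exact incentive compatibility, in time exponential only in the lifetime of private information.

> **Result II.** For every fixed horizon, there is a polynomial-time dynamic $\varepsilon$-BIC to BIC transformation for downward-closed settings with negligible loss in revenue and welfare.

> **Result III.** No reduction is polynomial in the horizon. This holds for one agent, even if the reduction may lose almost all of the welfare and needs to be only approximately BIC.

Thus the equivalence between Bayesian mechanism design and algorithm design survives many agents, long horizons and arbitrary intertemporal constraints. It fails when an agent both keeps old secrets and acquires new ones.

### 1.1 Our Results and Techniques

Values lie in $[0,1]$ in each period. An instance has *lifetime* $L$ if the periods can be cut into epochs of length at most $L$ such that each state is drawn afresh when an epoch begins. Every instance has lifetime $T$, and types that are independent over time have lifetime $1$. The algorithm and the feasibility constraint may depend on the entire history, across epochs.

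**Informal Theorem 1.** *From query access to an online algorithm we can implement a BIC and individually rational (IR) mechanism in which each agent's expected value is lower by at most $\varepsilon T$. The expected running time is $\mathrm{poly}(n,T)\cdot(2kL/\varepsilon)^{O(L^2)}$.*

**Informal Theorem 2.** *In a downward-closed setting, a mechanism in which no agent can gain more than $\varepsilon$ ex ante can be made BIC and IR. The loss in revenue and in welfare is at most $4n\sqrt{\varepsilon T}$, and the expected running time is $\mathrm{poly}(n)\cdot(2kT/\varepsilon)^{O(T^2)}$.*

**Informal Theorem 3.** *There are single-agent, downward-closed instances with $\mathrm{poly}(T)$ states in which a trivial algorithm has welfare $\frac12-2^{-T}$ and the optimum is at most $\frac12+2^{-T}$. Every $\varepsilon$-BIC mechanism making $2^{T/2}$ queries has welfare at most $2\varepsilon+o(1)$ on one of them.*

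**Why not match replicas to surrogates in every period?** The static reductions replace each report by a *surrogate* type. The agent wins her surrogate in a matching against simulated *replicas* of herself. The matching preserves the type distribution, so it does not disturb the other agents.

Over time this construction becomes circular. The value of a surrogate depends on later matchings. Those depend on the distribution of true states given the surrogate's history, which in turn depends on the current matching. Moreover, one agent's surrogate changes the decisions, and with them the evolution of all the other surrogates.

**The replica market.** We resolve the second problem by letting an agent choose the *noise* that drives her surrogate. As long as this noise stays uniform, every agent faces an exogenous environment.

We resolve the first problem by keeping the same replicas, in the same order, for a whole epoch. Each replica faces prices set only by its predecessors, so it solves a well-defined control problem. Capacities on the tree of noise sequences make the noise exactly uniform. Nested Bernoulli factories implement the entropy-regularized optimal control exactly.

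Our prices are centered, so some option always has a nonpositive price. This gives individual rationality directly. It also reduces the revenue analysis to a comparison of two inequalities.

**The lower bound.** The algorithm serves one type of agent by following her reports. A second, rare type can imitate the first. She adds the messages of an honest sumcheck prover to her private random states and reports the sums. Her states act as a one-time pad, so her reports have exactly the honest distribution, and no test or payment can single them out.

A truthful mechanism must therefore either stop serving the first type or serve the second type itself. To do the latter it must act as the prover.

**What remains open.** Our bounds leave a gap between $L$ and $L^2$ in the exponent, up to logarithms. The lower bound lets the designer stop service but not pause it. For Result II, it excludes a polynomial dependence on $T$ for inputs with small *ex ante* gains from lying, which is the class that our transformation accepts. It does not address inputs that are $\varepsilon$-BIC for every type.

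### 1.2 Further Related Work

**Static reductions.** Replica-surrogate matching is due to [HKM15], and a fractional version to [BH11]. From [DHKN17] we take the idea of serving replicas one at a time by a Gibbs distribution with online prices, and their exact sampler. Discounted payments come from earlier transformations for revenue [DW12, RW15]. Letting an agent occupy a surrogate without being served is the role of the $0$-surrogates of [COVZ19]. Conitzer et al. [CFPS20] preserve welfare as well as revenue when interim quantities are known. At $T=1$, our Theorem 3 gives the $O(n\sqrt\varepsilon)$ bound of [COVZ19] for explicit priors. Their transformation needs only samples.

**Impossibility results.** Earlier lower bounds for welfare concern dominant strategies [CIL12, PS14, BHL26] or exponentially large type spaces [GLT19]. In ours the state space is small and explicit, and the constraint is Bayesian. We use the sumcheck protocol [LFKN92] and a recursive form of secret sharing [Sha79]. That a verifier with little memory can check hard claims is familiar from [GKR15].

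**Dynamic mechanisms.** Parkes, Singh and Yanovsky [PSY04] obtain approximate truthfulness from near-optimal policies. Parkes and Duong [PD07] iron online algorithms for single-valued agents. Banihashem et al. [BHKKO24] turn online algorithms into posted prices for agents who arrive once. Zhang and Conitzer [ZC21] compute optimal dynamic mechanisms for one agent. Representing a type process by independent shocks is standard [ES07, PST14], as is charging for future utility in advance [ADH16]. Our capacities resemble the quotas of [JS07]. We know of no earlier black-box reduction, or lower bound for one, for agents with evolving private types.

### 1.3 Organization of the Paper

Section 2 gives the model and Section 3 two known tools. Section 4 constructs the replica market. Sections 5 and 6 apply it to welfare and to revenue. Section 7 proves the lower bounds and can be read independently of Sections 3–6.

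## 2 Preliminaries

In period $t$, agent $i$ privately learns a state $\theta_{i,t}$ from a set of size at most $k$. The designer then makes a decision $x_t$, which is worth $v_{i,t}(\theta_{i,t},x_t)\in[0,1]$ to her. The sequence $(x_1,\dots,x_T)$ must lie in an arbitrary feasible set. States are drawn independently across agents from
$$\theta_{i,t}\sim P_{i,t}(\cdot\mid\theta_{i,t-1},x_{t-1}),$$
where $P_{i,1}$ takes no arguments. The functions $v$ and $P$ are known. Utility is total value minus total payment.

**Lifetime.** The instance has *lifetime $L$* if the periods are partitioned into consecutive *epochs* of at most $L$ periods such that, whenever $t$ starts an epoch, $P_{i,t}(\cdot\mid\theta,x)$ does not depend on $\theta$.

**Algorithms.** An online algorithm makes feasible decisions $x_t=A_t(\theta_{\le t},\rho_{\le t})$, where $\rho_t$ is a fresh random string. A query specifies both arguments. We write $\mathrm{val}_i(A)$ for the expected total value of agent $i$.

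**Mechanisms.** In each period a mechanism collects private reports of the current states, makes a decision and charges payments. An agent observes the decisions and her own payments. In the following definitions the other agents are truthful.

- The mechanism is *BIC* if truthful reporting maximizes each agent's expected continuation utility after each of her histories, including those in which she has lied.
- It is *IR* if this continuation utility is nonnegative whenever she is about to report.
- It is *$\varepsilon$-BIC* if, for each initial state, no strategy gives her over $\varepsilon$ more than truthful reporting.

**Downward-closed settings.** Here $x_t=(x_{1,t},\dots,x_{n,t})$. Agent $i$ observes only the component $x_{i,t}$, and her values and transitions depend on the decision only through it. Replacing her component by a worthless outcome $\bot$ from some period onward preserves feasibility.

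For the upper bounds we count evaluations of $A$, $v$ and $P$, real arithmetic including logarithms, and uniform draws from $[0,1]$ as single steps. We write $[\ell]=\{0,\dots,\ell-1\}$, and $H$ denotes Shannon entropy.

## 3 Tools from the Literature

**Lemma 1 (soft maximum).** *Let $K$ be finite, $y\in\mathbb R^K$ and $\delta>0$. For $\lambda\in[0,1]$ let $\sigma^\lambda$ be the distribution on $K$ with $\sigma^\lambda(a)\propto e^{\lambda y_a/\delta}$. Then*
$$\delta\log\sum_{a\in K}e^{y_a/\delta}=\max_{\sigma}\{\sigma\cdot y+\delta H(\sigma)\}=\delta\log|K|+\int_0^1\sigma^\lambda\cdot y\,d\lambda,$$
*and the maximum is attained at $\sigma^1$.*

The first equality is the Gibbs variational principle. The second follows by differentiating $\delta\log\sum_a e^{\lambda y_a/\delta}$ in $\lambda$. It underlies implicit payment computation [HL10, BKS13].

**Theorem 1 (fast exponential Bernoulli race [DHKN17]).** *Let $\Lambda>4$. Given sample access to $m$ distributions on $[0,1]$ with means $\mu_a\in(0,1)$, one can output $a$ with probability exactly proportional to $e^{\Lambda\mu_a}$. This takes $O(\Lambda^4m^2\log(\Lambda m))$ samples and $\mathrm{poly}(\Lambda,m)$ time in expectation.*

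## 4 The Replica Market

Fix $\varepsilon\in(0,1)$ and set
$$\ell=\lceil 8kL^2/\varepsilon\rceil,\qquad N=\ell^{2L+6},\qquad \eta=\frac{\varepsilon}{2L},\qquad \delta=\frac{\varepsilon}{4L\log(2\ell)}.$$

### 4.1 Signals and Surrogates

Let $F_{i,t}(\theta,x,\cdot)$ be the inverse distribution function of $P_{i,t}(\cdot\mid\theta,x)$. It is a step function on $[0,1)$ with fewer than $k$ breakpoints.

In each period our mechanism assigns each agent a *signal* $s_{i,t}\in[\ell]$. It then draws uniform offsets $u_{i,t}\in[0,1)$ and a string $\rho_t$, and computes
$$\hat\theta_{i,t}=F_{i,t}\Big(\hat\theta_{i,t-1},x_{t-1},\frac{s_{i,t}+u_{i,t}}{\ell}\Big),\qquad x_t=A_t(\hat\theta_{\le t},\rho_{\le t}).\tag{1}$$
We call $\hat\theta_{i,t}$ the *surrogate* state. The list of all signals, offsets and strings is the *record*. The decisions are always feasible. If the signals are independent and uniform, then $(\hat\theta,x)$ is distributed as a run of $A$ on the true process.

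For the rest of this section fix an agent $i$, an epoch, and the record before that epoch. Call its periods *rounds* $1,\dots,L$. A shorter epoch simply has fewer rounds.

The *environment* $e_r$ is the part of the record in round $r$ other than agent $i$'s signal. Unless stated otherwise, its entries are drawn independently and uniformly. By (1), the decision in round $r$ is a function $x(w,e_{\le r})$ of agent $i$'s *path* of signals $w\in[\ell]^r$.

A *replica* is a simulated copy of agent $i$ with its own state and its own path. Its first state is drawn from the epoch's initial distribution. In round $r$ it takes an *action*, which appends a signal to its path $w$. Then $e_r$ is drawn, the replica earns a *reward*, and its state makes a transition under the decision $x(w,e_{\le r})$. We use two variants.

- **Welfare variant.** An action is a signal. The reward is the replica's value for $x(w,e_{\le r})$.
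- **Revenue variant.** The algorithm also outputs a payment $p(w,e_{\le r})\in[0,1]$, and $\alpha\in(0,1)$ is a parameter. An action is a signal together with a choice to stay or leave. A replica that has always stayed earns its value minus $(1-\alpha)p(w,e_{\le r})$. A replica that has ever chosen to leave receives $\bot$ and earns $0$, but goes on choosing signals.

In both variants rewards lie in $[-1,1]$ and there are at most $2\ell$ actions. Every signal is part of a *safe* action, meaning one whose reward is nonnegative.

Let $R^*$ be the expected total reward of agent $i$'s surrogate. That is, her signals are independent and uniform, she stays, and rewards are evaluated at the states $\hat\theta_i$.

### 4.2 Prices and Choices

The market has $N$ replicas, which share one environment. In every round they move in the order $1,\dots,N$.

Let $n_j(w)$ be the number of replicas before $j$ whose path begins with $w$. Suppose replica $j$ enters round $r$ with path $w$. Signal $s$ is *open* if $n_j(ws)<N/\ell^r$. Its *price* is $\eta\,h_j(w,s)$, where
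$$h_j(w,s)=n_j(ws)-n_j(w)/\ell .$$
An action is open if its signal is, and its price $\pi_a$ is the price of its signal. Replicas take only open actions.

**Observation 1.** *The prices of the $\ell$ signals sum to zero. A least loaded signal is open and has nonpositive price, and a closed signal has nonnegative price. For every fixed sequence of environments, each path of length $r$ is held by exactly $N/\ell^r$ replicas after round $r$.*

*Proof.* We have $\sum_s n_j(ws)=n_j(w)$. Also $n_j(w)<N/\ell^{r-1}$, because the replica's previous action was open, or because $r=1$. This gives the claims about prices and open signals. The last claim holds because the $\ell^r$ capacities add up to $N$. ∎

Let $I$ be what replica $j$ sees when it moves in round $r$. This consists of $e_{<r}$, its own earlier actions, and the states and actions of replicas $1,\dots,j-1$ up to and including round $r$. It determines the prices and the set $K$ of open actions.

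We define the following by backward induction on $r$, for all $j$ at once, with $V=0$ after the last round:
$$Q(\theta,a\mid I)=\mathbb E\big[\text{reward}+V(\theta^+\mid I^+)\big],$$
$$V(\theta\mid I)=\delta\log\sum_{a\in K}e^{(Q(\theta,a\mid I)-\pi_a)/\delta},\qquad \sigma(a\mid\theta,I)\propto e^{(Q(\theta,a\mid I)-\pi_a)/\delta}.$$
Here $\theta^+$ and $I^+$ are the replica's state and view in round $r+1$. The expectation is over $e_r$, the transitions, and the moves of replicas $1,\dots,j-1$ in round $r+1$, whose rules are already defined. A replica in state $\theta$ draws its action from $\sigma(\cdot\mid\theta,I)$.

Given the environment, no replica affects its predecessors. By Lemma 1,
$$V(\theta\mid I)=\max_{\sigma'}\big\{\sigma'\cdot(Q(\theta,\cdot\mid I)-\pi)+\delta H(\sigma')\big\},\tag{2}$$
where $\sigma'$ ranges over distributions on $K$. Hence $V$ is at least the expected total reward minus total price of any non-anticipating policy that takes open actions. Taking a safe action with a least loaded signal in every round shows that
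$$V\ge 0.\tag{3}$$

The *charge* of a replica in a round is $\sigma\cdot\pi-\delta H(\sigma)$, where $\sigma$ is the distribution it uses in that round.

### 4.3 The Market Preserves Reward

**Lemma 2.** *A uniformly random replica has expected total reward at least $R^*-\varepsilon$ and expected total charge at least $-\varepsilon$.*

*Proof.* Let $G_j$ and $C_j$ be the expected total reward and expected total price of replica $j$. Let $V_j$ be the expectation of its value $V$ in round 1. The entropy terms add up to at most $\delta L\log(2\ell)=\varepsilon/4$. Unrolling (2) therefore gives
$$0\le V_j\le G_j-C_j+\varepsilon/4.\tag{4}$$
In particular, $C_j\le 5L/4$.

*Step 1: a potential.* View $h_j$ as a vector indexed by all pairs $(w,s)$. When replica $j$ moves from $w$ to $ws$, the block $h_j(w,\cdot)$ gains $1$ in coordinate $s$ and loses $1/\ell$ in every coordinate. The block sums to zero, so its squared norm grows by $2h_j(w,s)+1-1/\ell$. Since $h_1=0$, for $1\le j\le N+1$ we get
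$$0\le\mathbb E\|h_j\|_2^2\le\frac2\eta\sum_{j'<j}C_{j'}+NL .$$
Taking $j=N+1$ in the outer inequality, and using $C_{j'}\le5L/4$ in the right-hand one, yields
$$\frac1N\sum_jC_j\ge-\frac{\eta L}{2}=-\frac\varepsilon4,\qquad \mathbb E\|h_j\|_2^2\le\frac{6L^2N}{\varepsilon}.\tag{5}$$
So the average total charge is at least $-\varepsilon/4-\varepsilon/4$.

*Step 2: signals are rarely closed.* Put $\beta=\varepsilon/(12L)$, and call $j$ *early* if $j-1\le(1-\beta)N$. At most $\beta N$ replicas are not early.

Iterating $n_j(ws)=n_j(w)/\ell+h_j(w,s)$ shows that every path $w$ of length $r$ satisfies
$$n_j(w)\le (j-1)/\ell^r+2\|h_j\|_2 .$$
So an early replica can meet a closed signal only if $2\|h_j\|_2\ge\beta N/\ell^L$. By (5) and Markov's inequality, this has probability at most
$$\frac{24L^2\ell^{2L}}{\varepsilon\beta^2N}=\frac{24L^2}{\varepsilon\beta^2\ell^6}\le\beta .$$
The last step uses $\ell\ge 8L^2/\varepsilon$.

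*Step 3: a comparison policy.* Generate the state of replica $j$ in round $r$ by applying $F$ to a uniform number $\xi_r$. Consider the policy that picks the signal $\lfloor\ell\xi_r\rfloor$ and stays. From the first time that this signal is closed, the policy instead takes safe actions with least loaded signals.

The signal $\lfloor\ell\xi_r\rfloor$ is uniform and independent of the current prices, so its expected price is zero. When it is closed, the policy pays no more than its price. In all later rounds the policy pays at most zero. Thus the expected total price is at most zero.

Now compare the replica with the surrogate driven by the signals $\lfloor\ell\xi_r\rfloor$, whose expected total reward is $R^*$. Suppose no closed signal has been met and the two states have agreed so far. Then the next two states come from the same step function, evaluated at two points of the same cell of length $1/\ell$. This also holds in round 1, where the previous state is irrelevant. The states differ only if that cell contains a breakpoint, which has probability at most $k/\ell$.

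For early $j$ it follows that
$$V_j\ge R^*-2L(\beta+kL/\ell).$$
For the other replicas, $V_j\ge0\ge R^*-L$. The average of the $V_j$ is therefore at least $R^*-3\beta L-2kL^2/\ell\ge R^*-\varepsilon/2$. By (4) and (5), the average of the $G_j$ is at least $R^*-\varepsilon$. ∎

### 4.4 Exact Sampling

The numbers $Q$ and $V$ are nested expectations over exponentially many environments. We never compute them.

**Lemma 3.** *Given $\theta$ and $I$, we can draw an action exactly from $\sigma(\cdot\mid\theta,I)$, and draw bounded unbiased estimates $\hat Q$ of $Q(\theta,a\mid I)$ and $\hat V$ of $V(\theta\mid I)$. Each draw takes expected time $\mathrm{poly}(n,T)\cdot N^{O(L)}$.*

*Proof.* We use backward induction on the round. Every recursive call uses fresh randomness.

To draw $\hat Q$, sample $e_r$ and the transitions. Let replicas $1,\dots,j-1$ move in round $r+1$. Return the reward plus $\hat V(\theta^+\mid I^+)$. This makes at most $N$ calls to the procedures for round $r+1$.

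Prices have magnitude at most $N$, so the bound on our estimates grows by at most $3N$ per round. Thus $\hat Q-\pi_a$ and $\hat V$ always lie in $[-B,B]$ with $B=3LN$.

For $\lambda\in[0,1]$, apply Theorem 1 with $\Lambda=4B/\delta$ to the samples
$$\frac12+\frac{\lambda(\hat Q(\theta,a\mid I)-\pi_a)}{4B},\qquad a\in K.$$
The output is distributed exactly as $\sigma^\lambda$ for the vector $Q-\pi$. Taking $\lambda=1$ gives the action.

To draw $\hat V$, pick $\lambda$ uniformly, draw $a\sim\sigma^\lambda$, and return $\delta\log|K|+\hat Q(\theta,a\mid I)-\pi_a$ with a fresh $\hat Q$. This is unbiased by Lemma 1.

Each procedure makes $N^{O(1)}$ calls to the next round in expectation, and each call has uniformly bounded expected cost given the past. Multiplying over $L$ rounds gives the stated time. ∎

## 5 Black-Box Reduction for Welfare

**Mechanism 1.** At the start of each epoch, for each agent $i$, draw $J_i\in\{1,\dots,N\}$ uniformly and create replicas $1,\dots,J_i-1$ of her. She takes the place of replica $J_i$. In each round:

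1. For each agent, let her replicas move. This determines her view $I$.
2. Receive her report $\theta'$ and draw her action $a\sim\sigma(\cdot\mid\theta',I)$. Charge her $\hat Q(\theta',a\mid I)-\hat V(\theta'\mid I)$.
3. With the signals of these actions, compute and implement the decision (1). Update all replicas using the realized environments.
4. If another epoch begins in the next period, charge each agent an *entry fee*. To compute it, independently simulate a position, the replicas and her own state for round 1 of that epoch, and draw $\hat V$.

In the revenue variant an agent also pays $(1-\alpha)p$ as long as she has not left. After leaving she receives $\bot$ in place of her component. The surrogates evolve by (1) regardless of who has left.

The markets were defined for a uniform environment, but each now runs on the signals produced by the others. The next lemma shows that this makes no difference.

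**Lemma 4.** *Suppose all agents other than $i$ are truthful, and let $i$ use any strategy. Then the record and the history of agent $i$ and her markets have the same joint distribution as if the other agents' signals were independent and uniform. If $i$ is truthful too, all signals are independent and uniform.*

*Proof.* Condition on all offsets and strings. Group each agent with her markets into a *box*. The boxes have independent private randomness. In each period a box outputs a signal, which is determined by its private randomness and the earlier record.

Fix an array $s$ of signals for all agents and periods. Let $E_m$ be the event that box $m$ outputs its row of $s$ when it is fed the record given by $s$. This event depends only on the randomness of box $m$. The real signals equal $s$ exactly when all the events $E_m$ occur.

Consider a truthful agent $m$ at the start of an epoch. Given the record, her state is a fresh draw from the epoch's initial distribution. Imagine adding the replicas after $J_m$. Then she and her replicas evolve as the full market in a fixed environment, whose law does not depend on $J_m$. By Observation 1, she follows any given path of length $r$ with probability exactly $\ell^{-r}$. Multiplying over the epochs gives $\Pr[E_m]=\ell^{-T}$.

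Hence, for every event $E$ concerning the randomness of box $i$,
$$\Pr[E\text{ and the signals equal }s]=\Pr[E\cap E_i]\cdot\ell^{-(n-1)T}.$$
The same formula holds when the other signals are independent and uniform, which proves the first claim. If $i$ is truthful, then also $\Pr[E_i]=\ell^{-T}$, which proves the second. ∎

**Lemma 5.** *In both variants, Mechanism 1 is BIC and IR.*

*Proof.* Reveal to agent $i$ the past record and her view $I$. We show by backward induction over the periods that her best continuation utility in state $\theta$ is $V(\theta\mid I)$, and that truthful reporting attains it.

First consider the end of an epoch. Given the record, her next state, position and replicas are independent of her past. The expected entry fee thus equals her expected optimal continuation utility. Everything after the current epoch contributes zero, whatever she has reported.

By this remark, Lemma 4 and the induction hypothesis, action $a$ is worth $Q(\theta,a\mid I)$ to her before the charge in step 2. If she reports $\theta'$, her action has distribution $\sigma'=\sigma(\cdot\mid\theta',I)$. By (2), her expected payment in step 2 is
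$$\sigma'\cdot Q(\theta',\cdot\mid I)-V(\theta'\mid I)=\sigma'\cdot\pi-\delta H(\sigma').\tag{6}$$
Her utility is then $\sigma'\cdot(Q(\theta,\cdot\mid I)-\pi)+\delta H(\sigma')$. By (2) again, this is at most $V(\theta\mid I)$, with equality for $\theta'=\theta$.

Truthful reporting does not use the extra information, so it remains optimal without it. IR follows from (3). ∎

**Theorem 2.** *Let $A$ be an online algorithm for an instance with lifetime $L$, and let $\varepsilon\in(0,1)$. The welfare variant of Mechanism 1 is feasible, BIC and IR. Each agent $i$ has expected value at least $\mathrm{val}_i(A)-\varepsilon T$ and expected payment at least $-\varepsilon T$. The expected running time and number of queries are $\mathrm{poly}(n,T)\cdot(2kL/\varepsilon)^{O(L^2)}$.*

*Proof.* Lemmas 5 and 3 give the incentive properties and the running time. By Lemma 4, in each epoch a truthful agent is distributed as a uniformly random replica of the market in Section 4. Her signals and everyone else's are uniform, so the expectations of $R^*$ over the epochs sum to $\mathrm{val}_i(A)$.

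Now apply Lemma 2 to each of the at most $T$ epochs. For the payments, (6) is her charge, and entry fees have nonnegative expectation by (3). ∎

Replacing $\varepsilon$ by $\varepsilon/(nT)$ makes the total welfare loss at most $\varepsilon$. The running time remains fully polynomial for each fixed $L$.

## 6 Dynamic ε-BIC to BIC Transformation

Consider a downward-closed setting. Let $M$ be a mechanism given in the same form as an online algorithm, which also outputs payments $p_{i,t}\in[0,1]$. Write $\mathrm{Rev}_i(M)$ for the expected total payment of agent $i$.

We say that $M$ has *regret* at most $\varepsilon$ if no agent can raise her ex ante expected utility by more than $\varepsilon$ by misreporting or by leaving for good. This must hold even when she is shown the reports and random strings of earlier periods. A mechanism that is $\varepsilon$-BIC and IR under this information has regret at most $\varepsilon$.

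**Theorem 3.** *Given query access to a mechanism $M$ with regret at most $\varepsilon\in(0,1)$, we can implement a feasible, BIC and IR mechanism $M'$ such that, for every agent $i$,*
$$\mathrm{Rev}_i(M')\ge\mathrm{Rev}_i(M)-4\sqrt{\varepsilon T},\qquad \mathrm{val}_i(M')\ge\mathrm{val}_i(M)-3\sqrt{\varepsilon T}.$$
*The expected running time and number of queries are $\mathrm{poly}(n)\cdot(2kT/\varepsilon)^{O(T^2)}$.*

*Proof.* Let $M'$ be the revenue variant of Mechanism 1, with one epoch of length $L=T$ and $\alpha=\sqrt{\varepsilon/T}$. It is feasible by downward closure. Lemmas 5 and 3 give the incentive properties and the running time.

Fix $i$. Put $\mathrm{Rev}=\mathrm{Rev}_i(M)$ and $U=\mathrm{val}_i(M)-\mathrm{Rev}$, so that $R^*=U+\alpha\,\mathrm{Rev}$. Let $G$ be her expected total reward in $M'$. Let $Z$ be the expected sum of the undiscounted payments $p_{i,t}$ over the periods before she leaves.

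An agent facing $M$ can imitate this behavior. She simulates her own market, reports her surrogate's states, and leaves when her action says so. To simulate the market she needs the past signals and offsets of the other agents. She can sample them from their conditional distribution given those agents' reports. By Lemma 4 this strategy has utility $G-\alpha Z$ in $M$.

The regret bound and Lemma 2 now give
$$U+\alpha\,\mathrm{Rev}-\varepsilon\le G\le U+\varepsilon+\alpha Z .$$
Thus $Z\ge\mathrm{Rev}-2\varepsilon/\alpha$. Since $\mathrm{Rev}\le T$ and her expected total charge is at least $-\varepsilon$,
$$\mathrm{Rev}_i(M')\ge(1-\alpha)Z-\varepsilon\ge\mathrm{Rev}-\alpha T-2\varepsilon/\alpha-\varepsilon\ge\mathrm{Rev}-4\sqrt{\varepsilon T}.$$
Similarly,
$$\mathrm{val}_i(M')=G+(1-\alpha)Z\ge U+\mathrm{Rev}-\varepsilon-2\varepsilon/\alpha\ge\mathrm{val}_i(M)-3\sqrt{\varepsilon T}.\qquad∎$$

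## 7 Exponential Dependence on the Lifetime Is Necessary

The mechanisms in this section need not be IR, and they may make arbitrary payments of finite expectation in either direction.

### 7.1 The Instances

Let $T\ge2$ and $D\in\{1,3\}$. Let $\mathbb F$ be a field of size $q$ and characteristic two. Let $\mathcal P$ be the set of univariate polynomials over $\mathbb F$ of degree at most $D$, and write $\Sigma g=g(0)+g(1)$.

**Definition 1.** A *sum tree* assigns a value $\gamma(u)\in\mathbb F$ to each sequence $u$ of at most $T-1$ field elements. For each $u$ shorter than $T-1$, the map $z\mapsto\gamma(u,z)$ must be given by a polynomial $\gamma_u\in\mathcal P$ with $\Sigma\gamma_u=\gamma(u)$.

The sequences of length $T-1$ are the *leaves*. For a leaf $u$ we put $\gamma_u(z)=\gamma(u)z$, so that $\Sigma\gamma_u=\gamma(u)$ holds there too. Each sum tree defines an instance with one agent.

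**States.** The state is $(b,y_t)$. The bit $b$ never changes and equals $1$ with probability $\mu\in(0,1)$. We call it her *type*. The triple $y_t=(z_t,c_t,g_t)\in\mathbb F\times\mathbb F\times\mathcal P$ is independent of $b$ and evolves as follows:

- $z_1=c_1=0$, and $g_1$ is uniform in $\mathcal P$.
- $z_{t+1}$ is uniform in $\mathbb F$, and $c_{t+1}=c_t+z_tz_{t+1}$.
- $g_{t+1}$ is uniform among the polynomials in $\mathcal P$ with $\Sigma g_{t+1}=g_t(z_{t+1})$.

A trajectory of triples that has positive probability is a *walk*. There are $k=2q^{D+3}$ states, and the transitions do not depend on the decisions.

**Decisions.** In each period the designer outputs a triple $\hat y_t=(\hat z_t,\hat c_t,\hat g_t)$, or stops and outputs $\bot$ from then on. The triples must form a walk. If the designer never stops, the last decision must also carry the *label*
$$\omega=\Sigma\hat g_T+\gamma(\hat z_2,\dots,\hat z_T).$$
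This setting is downward-closed.

**Values.** Only the last decision has value.

- Type $0$ *wins* and gets $1/2$ if $(\hat z_T,\hat c_T,\Sigma\hat g_T)=(z_T,c_T,\Sigma g_T)$.
- Type $1$ *wins* and gets $1$ if $(\hat z_T,\hat c_T,\omega)=(z_T,c_T,\Sigma g_T)$.

**The algorithm.** If the first state has $b=0$, the algorithm $A$ outputs $\hat y_t=y_t$, stopping if its input ceases to be a walk. If $b=1$, it stops at once.

Its welfare is $(1-\mu)/2$, and no policy exceeds $(1+\mu)/2$. Charging $1/2$ for a first report of $b=0$ turns $A$ into a mechanism with revenue $(1-\mu)/2$ and regret at most $\mu/2$. Both statements hold for arbitrarily small $\mu$. An optimal policy with no payments is exactly BIC, so the obstacle below is purely computational.

### 7.2 A Good Mechanism Finds the Root

Put $\Delta=4T/q$. We first show that a walk which departs from the true one rarely rejoins it.

**Lemma 6.** *Let $(\hat y_t)$ be a walk, possibly stopped, in which $\hat y_t$ depends only on $y_1,\dots,y_t$ and independent randomness. Outside an event of probability at most $\Delta$, the following hold.*

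1. *If $(\hat z_T,\hat c_T)=(z_T,c_T)$, then $(\hat z_t,\hat c_t)=(z_t,c_t)$ for all $t$.*
2. *If in addition $\Sigma\hat g_T=\Sigma g_T$, then $\hat g_t=g_t$ for all $t<T$.*

*Proof.* The polynomials $(\hat c_t-c_t)+(\hat z_t-z_t)z$ and $\hat g_t(z)-g_t(z)$ are determined before $z_{t+1}$ is drawn. Exclude the event that, for some $t$, one of them is nonzero and has $z_{t+1}$ as a root. Its probability is at most $(1+D)T/q\le\Delta$.

If $(\hat z_{t+1},\hat c_{t+1})=(z_{t+1},c_{t+1})$, then the first polynomial vanishes at $z_{t+1}$, so it is zero. If also $\Sigma\hat g_{t+1}=\Sigma g_{t+1}$, the same is true of the second. Both claims follow by backward induction. ∎

Let $u_t=(z_2,\dots,z_t)$, and define the *masked walk*
$$y'_t=(z_t,c_t,g'_t),\qquad g'_t=g_t+\gamma_{u_t}.$$
The polynomial $g'_1$ is uniform. Given the past and $z_{t+1}$, the polynomial $g'_{t+1}$ is uniform among those with
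$$\Sigma g'_{t+1}=g_t(z_{t+1})+\gamma(u_t,z_{t+1})=g'_t(z_{t+1}).$$
So $(y'_t)$ has the same distribution as $(y_t)$. The prefixes of the two walks determine each other, and hence Lemma 6 applies to $(y'_t)$ as well.

Fix a mechanism, and let $W_b$ be the probability that a truthful agent of type $b$ wins.

**Lemma 7.** *An $\varepsilon$-BIC mechanism has welfare at most $W_1+\Delta+2\varepsilon$.*

*Proof.* Let $p_b$ be the expected payment of a truthful agent of type $b$. Type $0$ can report $(1,y_t)$ in every period, so
$$W_0/2-p_0\ge-p_1-\varepsilon .$$

Type $1$ can report $(0,y'_t)$. The mechanism then runs exactly as it does against a truthful agent of type $0$. So she pays $p_0$ in expectation, and with probability $W_0$ we have $(\hat z_T,\hat c_T,\Sigma\hat g_T)=(z_T,c_T,\Sigma g'_T)$.

In that case, outside the event of Lemma 6, we have $\hat z_t=z_t$ for all $t$. The label is then $\Sigma g'_T+\gamma(u_T)=\Sigma g_T$, and she wins. Therefore
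$$W_1-p_1\ge W_0-\Delta-p_0-\varepsilon .$$

Adding the two inequalities gives $W_0/2\le W_1+\Delta+2\varepsilon$. The welfare is $(1-\mu)W_0/2+\mu W_1$, which satisfies the same bound. ∎

**Lemma 8.** *Run the mechanism against a truthful agent of type $1$. Let $\Gamma=\Sigma(\hat g_1+g_1)$, with $\Gamma=0$ if the mechanism stops at once. Then*
$$\Pr[\text{she wins and }\Gamma\ne\gamma(\emptyset)]\le\Delta .$$

*Proof.* Apply Lemma 6 to the masked walk, and suppose she wins outside the exceptional event. By part 1, $(\hat z_2,\dots,\hat z_T)=u_T$. Hence
$$\Sigma\hat g_T=\omega+\gamma(u_T)=\Sigma g_T+\gamma(u_T)=\Sigma g'_T .$$
By part 2, $\hat g_1=g_1+\gamma_\emptyset$. So $\Gamma=\Sigma\gamma_\emptyset=\gamma(\emptyset)$. ∎

### 7.3 The Query Lower Bound

Take $D=1$. The sum trees form a finite vector space over $\mathbb F$. Let $\gamma$ be a uniformly random element of it.

**Lemma 9.** *An algorithm that adaptively reads fewer than $2^{T-1}$ leaves guesses $\gamma(\emptyset)$ with probability at most $1/q$.*

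*Proof.* We claim that for any set $S$ of fewer than $2^d$ leaves in a tree of depth $d$, some sum tree vanishes on $S$ and has root value $1$. This is clear for $d=0$.

For $d\ge1$, at most one child of the root has $2^{d-1}$ or more leaves of $S$ below it. Let $z^*$ be that child, or any child if there is none. Give each child $z$ the value $z+z^*$. This is consistent with root value $1$, because $z^*+(1+z^*)=1$. Below $z^*$, use the zero tree. Below any other $z$, use $z+z^*$ times the tree supplied by induction. This proves the claim.

Now condition on the algorithm's randomness and on the answers it receives. Then $\gamma$ is uniform on a coset of the subspace of trees that vanish on the leaves it read. By the claim, the root value is uniform on this coset. ∎

**Theorem 4.** *Let $T\ge2$, let $q$ be a power of two, and let $\mu\in(0,1)$. Consider the instances above with $D=1$, which have $2q^4$ states. Suppose a reduction is feasible and $\varepsilon$-BIC on each of them. Suppose that on every report sequence it makes at most $\nu$ queries in expectation, to $A$ or to a membership oracle for the feasible set. Then on some instance its welfare is at most*
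$$2\varepsilon+\frac{9T}{q}+\frac{\nu}{2^{T-1}}.$$
*If it is IR, its revenue satisfies the same bound.*

*Proof.* The values and transitions do not depend on $\gamma$, and each query can be answered by reading one leaf. By Markov's inequality and Lemma 9,
$$\Pr[\Gamma=\gamma(\emptyset)]\le 1/q+\nu/2^{T-1}$$
over a random $\gamma$. By Lemma 8, some $\gamma$ has $W_1\le1/q+\nu/2^{T-1}+\Delta$. Lemma 7 gives the bound on welfare. Under IR, revenue is at most welfare. ∎

Choosing $q=\Theta(T^2)$ and $\mu=2^{-T}$ gives Informal Theorem 3. These instances have lifetime $L=T$, so the running times in Theorems 2 and 3 cannot be improved to $2^{o(L)}\cdot\mathrm{poly}(n,k,T,1/\varepsilon)$.

### 7.4 Seeing the Code Does Not Help

Let $\varphi$ be a CNF formula with $T-1$ variables, each occurring at most three times. Computing the parity of its number of satisfying assignments is $\oplus\mathsf P$-complete. Indeed, the occurrences of a variable can be replaced by copies joined in a cycle of implications, and this preserves the number of solutions.

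Write a literal as $z_j$ or $1-z_j$, and define
$$f(z)=\prod_{\text{clauses }C}\Big(1-\prod_{l\in C}(1-l)\Big),\qquad \gamma(u)=\sum_{z\in\{0,1\}^{T-1-|u|}}f(u,z).$$
The polynomial $f$ has degree at most three in each variable, so $\gamma$ is a sum tree with $D=3$. Its root value is the parity in question, and its leaves can be computed in polynomial time.

Fix an integer $d\ge1$. Let $q$ be the least power of two with $q\ge16T^{d+1}$, and let $\mu=2^{-T}$. The resulting instance has $\mathrm{poly}(T)$ states. Both the feasibility test and the algorithm $A$ run in polynomial time, and $A$ is within $2^{-T}$ of optimal.

**Theorem 5.** *Fix $d\ge1$ and $\varepsilon\ge0$. Suppose a randomized polynomial-time algorithm, given $\varphi$, runs a feasible $\varepsilon$-BIC mechanism for this instance with welfare at least $2\varepsilon+T^{-d}$. Then $\oplus\mathsf P\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}\subseteq\mathsf{BPP}$.*

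*Proof.* Put $\tau=T^{-d}/4$, so that $\Delta\le\tau$. Lemma 7 gives $W_1\ge3\tau$. Simulate the mechanism against a truthful agent of type $1$. By Lemma 8, she wins with $\Gamma=\gamma(\emptyset)$ with probability at least $2\tau$. She wins with a wrong $\Gamma$ with probability at most $\tau$.

Repeat the simulation $O(\tau^{-2})$ times, and output whichever of $0$ and $1$ occurs more often as $\Gamma$ in the winning runs. By Hoeffding's inequality this is $\gamma(\emptyset)$ with probability at least $2/3$. The last assertion follows from [VV86]. ∎
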